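# Homogeneity in 3-manifold groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which closed orientable aspherical 3-manifolds have a homogeneous fundamental group, that is, one in which tuples with the same first-order properties differ by an automorphism. The only exceptions have geometry $\mathbb H^2\times\mathbb R$, and we list them. Outside this geometry, we show that the manifold is determined by the first-order theory of its group. Inside it, we classify the groups up to elementary equivalence, apart from one family of circle bundles. We also give virtually free groups which are not homogeneous.

## 1. Introduction

The solution of Tarski's problem by Sela [Se1] and Kharlampovich–Myasnikov [KM] suggests two questions about any geometrically defined class of groups. Which of its members have the same first-order theory? And in which of them can first-order formulas tell apart the orbits of the automorphism group? This paper treats both questions for fundamental groups of closed aspherical 3-manifolds.

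The *type* of a finite tuple in a group $G$ is the set of formulas without parameters that it satisfies. The group is *homogeneous* if tuples of the same type always lie in the same orbit of $\operatorname{Aut}(G)$. We write $G\equiv H$ when $G$ and $H$ satisfy the same sentences.

Perin–Sklinos [PS] and Ould Houcine [OH] proved that free groups are homogeneous. Most surface groups are not [PS], and Dente-Byron and Perin [DP] characterized the homogeneous torsion-free hyperbolic groups. In dimension three, the groups of closed hyperbolic manifolds are homogeneous [OH] and have distinct theories [Se2]. Nil and Sol manifolds are covered by work of Lasserre [La], and the homogeneity of crystallographic groups was studied by André and Paolini [AP]. To our knowledge, both questions were open for non-geometric manifolds, and for Seifert manifolds over hyperbolic orbifolds other than products.

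All 3-manifolds below are connected and orientable. A closed manifold $M$ with geometry $\mathbb H^2\times\mathbb R$ is Seifert fibred over a hyperbolic orbifold, with Euler number zero. The invariants $\beta_j/\alpha_j$ of its singular fibres form a multiset $I(M)$ in $\mathbb Q/\mathbb Z$. Let $n(M)$ be the least common multiple of the $\alpha_j$. Our main result is the following.

**Theorem 1.1.** *Let $M$ be a closed aspherical 3-manifold.*

1. *If $M$ does not have geometry $\mathbb H^2\times\mathbb R$, then $\pi_1M$ is homogeneous.*
2. *If it does, then $\pi_1M$ is homogeneous if and only if the surface underlying the base orbifold is $S^2$ or $\mathbb RP^2$, and every integer $k$ with $k\,I(M)=I(M)$ satisfies $k\equiv\pm1 \pmod{n(M)}$.*

For instance, over the sphere the invariants $(\frac17,\frac17,\frac57)$ give a homogeneous group, while $(\frac17,\frac27,\frac47)$ do not.

In most cases we obtain more. A finitely generated group is *prime* if the $\operatorname{Aut}$-orbit of a generating tuple is defined by a single formula.

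**Theorem 1.2.** *If a closed aspherical 3-manifold has neither geometry $\mathbb E^3$ nor $\mathbb H^2\times\mathbb R$, then its fundamental group is prime.*

For $M$ with geometry $\mathbb H^2\times\mathbb R$ and $k$ prime to $n(M)$, let $M^{(k)}$ be the manifold with the same base, Euler number zero and invariants $k\,I(M)$. Call $M$ *exceptional* if it is a circle bundle of Euler number zero over a closed surface of even negative Euler characteristic.

**Theorem 1.3.** *Let $M$ and $N$ be closed aspherical 3-manifolds.*

1. *If $M$ does not have geometry $\mathbb H^2\times\mathbb R$, then $\pi_1M\equiv\pi_1N$ if and only if $N$ is homeomorphic to $M$.*
2. *If $M$ has this geometry and is not exceptional, then $\pi_1M\equiv\pi_1N$ if and only if $N$ is homeomorphic to some $M^{(k)}$.*
3. *If $M$ is the product of a hyperbolic surface and a circle, then $\pi_1M\equiv\pi_1N$ if and only if $N$ is also such a product.*

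One family remains: the exceptional bundles over non-orientable surfaces. The theorem separates them from all other closed aspherical 3-manifolds, but we do not decide whether their theories depend on the genus.

The pairs $M,M^{(k)}$ are those which Hempel [He] found to have the same finite quotients. There are also Sol manifolds [Fu] and graph manifolds [Wi] which finite quotients cannot distinguish. By Theorem 1.3, first-order sentences do distinguish them.

André [An] raised the question of whether all finitely generated virtually free groups are homogeneous. The evidence against it in [An] and [AP] concerns formulas with two or three blocks of quantifiers. The obstruction behind Theorem 1.1(2) answers the question.

**Proposition 1.4.** *There are finitely generated virtually free groups which are not homogeneous.*

The plan of the proof of Theorem 1.2 comes from [PS], which builds on [Pe]. One splits the group into rigid and surface-like pieces and controls the rigid ones by a finite factor set. A formula then records what an endomorphism does to each piece up to conjugation, and one studies the *preretractions* which result. Our groups are usually not hyperbolic, so we recover the surface-like pieces from centralizers. The use of ultrapowers of $\mathbb Z$ in the negative results is in the spirit of Oger [Og1].

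Section 2 contains the model theory we need, and Section 3 the facts on orbifolds and on the geometric decomposition. Factor sets are constructed in Section 4, and preretractions are studied in Section 5. We prove Theorems 1.2 and 1.1 in Section 6, Theorem 1.3 in Section 7, and Proposition 1.4 in Section 8.

## 2. Model-theoretic tools

### 2.1. Prime groups

Let $G=\langle\bar a\mid R\rangle$ be finitely presented. We identify a homomorphism $\varphi:G\to H$ with the tuple $\varphi(\bar a)$. A *condition* is a formula $\theta(\bar x)$ without parameters which includes the relations $R(\bar x)=1$, so that its solutions are homomorphisms. A condition may refer to $\varphi(g)$ for finitely many given $g\in G$, since these are words in $\bar x$.

Thus $G$ is prime exactly when some condition satisfied by the identity has only automorphisms as solutions in $G$. This is equivalent to $G$ being a prime model of its theory (see [Ma, Section 4.2]).

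**Lemma 2.1.** *Let $\theta$ be a condition satisfied by the identity of $G$. If $\bar u$ and $\bar v$ have the same type in $G$, then some solution of $\theta$ in $G$ sends $\bar u$ to $\bar v$. In particular, a prime group is homogeneous.*

*Proof.* Write $\bar u=\bar u(\bar a)$. The formula $\exists\bar x\,(\theta(\bar x)\wedge\bar y=\bar u(\bar x))$ holds for $\bar u$, hence for $\bar v$. ∎

**Lemma 2.2.** *If $G$ is prime and $H\equiv G$, then $G$ embeds elementarily in $H$. Moreover, a finitely generated elementary subgroup of a finitely presented group is a retract.*

*Proof.* Let $\theta$ define the orbit of $\bar a$. For every formula $\chi$ true of $\bar a$, the sentence $\forall\bar x\,(\theta\to\chi)$ holds in $G$, hence in $H$. So any solution of $\theta$ in $H$ is an elementary embedding, and a solution exists.

For the second statement, express the generators of the subgroup as words in the generators of the group. Together with the defining relations, this gives a finite system of equations with parameters in the subgroup. A solution in the subgroup defines a retraction. ∎

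### 2.2. Ultrapowers

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$, and write $G^\omega$ for the ultrapower of $G$. Groups with isomorphic ultrapowers are elementarily equivalent. Tuples of $G$ related by an automorphism of $G^\omega$ have the same type.

**Lemma 2.3.** *If $k$ and $n\geq1$ are coprime, the group $\mathbb Z^\omega$ has an automorphism $\sigma$ with $\sigma(m)-km\in n\mathbb Z^\omega$ for all $m$.*

We then write $\sigma\equiv k\pmod n$.

*Proof.* The natural map $\mathbb Z^\omega\to\widehat{\mathbb Z}$ is onto and its kernel $D$ is divisible, so $\mathbb Z^\omega\cong D\oplus\widehat{\mathbb Z}$. Take the identity on $D$, and on $\widehat{\mathbb Z}$ take multiplication by a unit congruent to $k$ modulo $n$. ∎

## 3. Orbifolds and the geometric decomposition

### 3.1. Endomorphisms of orbifold groups

Let $O$ be a compact hyperbolic 2-orbifold whose only singularities are cone points. Its group $B$ has generators $a_1,\dots,a_h,c_1,\dots,c_r$, where the $c_j$ correspond to the cone points and boundary components. The relations are $c_j^{\alpha_j}=1$ for each cone point, and
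$$W c_1\cdots c_r=1.$$
Here $W=[a_1,a_2]\cdots[a_{h-1},a_h]$ if $O$ is orientable, and $W=a_1^2\cdots a_h^2$ otherwise. Let $w:B\to\{\pm1\}$ be the orientation character.

On a group equipped with a character $w$, a *cocycle* is a map $\delta$ to an abelian group such that $\delta(xy)=\delta(x)+w(x)\delta(y)$. A cocycle is a homomorphism on $\ker w$, and it satisfies $\delta(xyx^{-1})=w(x)\delta(y)$ for $y\in\ker w$. It also kills $x^2$ when $w(x)=-1$. In particular, cocycles vanish on $W$. An example is $\eta=(1-w)/2$.

**Lemma 3.1.** *An endomorphism $\rho$ of $B$ with $w\rho=w$ is an automorphism in each of the following cases.*

1. *Its image has finite index.*
2. *$O$ has boundary, and $\rho$ sends each boundary generator to a conjugate of a non-trivial power of itself.*
3. *$O$ is closed with at least one cone point, and the $\rho(c_j)$ are non-trivial and lie in pairwise non-conjugate maximal finite subgroups.*
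4. *$O$ is a closed surface of odd Euler characteristic.*

*Proof.* Put $H=\rho(B)$.

(1) Let $m=[B:H]$, and let $K\leq H$ be an orientable surface subgroup of finite index $d$. Put $\epsilon=2$ if $O$ is closed, and $\epsilon=1$ otherwise. Finite covers of $O$ satisfy $b_1\leq\epsilon-\chi$, with equality for orientable surfaces. Since $\rho^{-1}(K)$ has index $d$ in $B$ and maps onto $K$,
$$\epsilon+d|\chi(O)|\ \geq\ b_1(\rho^{-1}(K))\ \geq\ b_1(K)=\epsilon+dm|\chi(O)|.$$
So $m=1$, and $\rho$ is an automorphism because $B$ is Hopfian.

In the other cases, suppose that $H$ has infinite index. A compact core of the corresponding cover has a boundary component which does not cover a boundary component of $O$. Eliminating its generator shows that $H$ is a free product of cyclic groups. Among the factors there is one for each cone point of the cover, and one for each of its compact boundary components.

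(2) and (3). In case (2), let $c_1$ be a boundary generator. The elements $\rho(c_j)$ mentioned in the hypothesis are conjugate in $H$ into distinct factors. Let $C$ be the factor corresponding to $\rho(c_1)$. Let $\delta:H\to C$ be the cocycle which is the identity on $C$ and zero on the other factors. Then $\delta\rho(c_1)\neq0$, whereas $\delta\rho(c_j)=0$ for $j\neq1$. (In case (2), the cone generators are killed because $C\cong\mathbb Z$.) This contradicts $Wc_1\cdots c_r=1$.

(4) Here $H$ is free, so $w|_H=(-1)^\nu$ for a homomorphism $\nu:H\to\mathbb Z$. The relation gives $\sum_i\nu\rho(a_i)=0$. But this is a sum of an odd number of odd integers. ∎

### 3.2. The tree of the decomposition

We use geometrization throughout, and refer to [AFW] for the standard facts recalled here. Until the end of Section 5, $M$ is a closed aspherical 3-manifold which is neither Seifert fibred nor a Sol manifold, and $G=\pi_1M$.

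The geometric decomposition cuts $M$ along tori and Klein bottles. Each piece is either hyperbolic of finite volume, or Seifert fibred over a hyperbolic orbifold with boundary. Lifting the decomposition to the universal cover gives a dual tree $T$, on which $G$ acts cocompactly. The tree is a point if $M$ is hyperbolic, and the edges coming from Klein bottles can be inverted. We write $G_v$ and $G_e$ for pointwise stabilizers.

- Each edge group $G_e$ is isomorphic to $\mathbb Z^2$. The setwise stabilizer of $e$ is $G_e$, or a Klein bottle group containing it with index 2.
- At a hyperbolic vertex, the groups of distinct edges intersect trivially.
- At a Seifert vertex $v$, the regular fibre generates a normal subgroup $Z_v=\langle z_v\rangle$ of $G_v$. The orbifold group $B_v=G_v/Z_v$ acts on it by its orientation character. The groups of two distinct edges at $v$ intersect in $Z_v$. The map $e\mapsto G_e/Z_v$ is a bijection from the edges at $v$ to the maximal boundary subgroups of $B_v$.
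- If $v$ and $v'$ are adjacent Seifert vertices, then $Z_v\cap Z_{v'}=1$.

It follows that the fixed set of a non-trivial element of $Z_v$ is exactly the star of $v$, and that no non-trivial element fixes a segment of length 3. Moreover, $G_v$ fixes only $v$ and $G_e$ fixes only $e$. In particular $G_e$ is its own centralizer.

## 4. Factor sets and fibre elements

The two results of this section make the vertices of $T$ accessible to first-order formulas. The first handles the hyperbolic vertices.

**Proposition 4.1.** *Let $P$ be the group of a hyperbolic 3-manifold of finite volume. There is a finite set $S\subset P\setminus\{1\}$ such that every homomorphism $P\to G$ killing no element of $S$ is injective. Up to conjugation, there are only finitely many embeddings $P\to G$.*

The second handles the Seifert vertices. A *fibre element* is a non-trivial element of some $Z_v$. It determines $v$ as the centre of its fixed set.

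**Lemma 4.2.** *An element $x\neq1$ is a fibre element if and only if its centralizer $C(x)$ contains two elements whose squares do not commute. Two fibre elements belong to the same vertex if and only if they have the same centralizer. They belong to adjacent vertices if and only if they commute and have different centralizers.*

Proposition 4.1 is an instance of the Bestvina–Paulin method [Be, Pa]; see [GHL] for a general study of homomorphisms to 3-manifold groups. It rests on the following theorem of Morgan and Shalen, which also follows from [BF, Theorem 9.5].

**Theorem 4.3 ([MS]).** *Any action of the group of a finite volume hyperbolic 3-manifold on a real tree with abelian arc stabilizers has a global fixed point.*

*Proof of Proposition 4.1.* Call a sequence of homomorphisms $\varphi_i$ from $P$ *stably injective* if each non-trivial element lies in only finitely many of the kernels.

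**Claim.** Let $\varphi_i:P\to Q$ be stably injective. Suppose that $Q$ acts on a space $X$ in one of two ways:

(a) $X$ is a simplicial tree, edge groups are abelian, and no non-trivial element fixes a segment of length 3;

(b) $X=\mathbb H^3$ and $Q$ is a torsion-free Kleinian group.

Put $\lambda_i=\inf_{x\in X}\max_a d(x,\varphi_i(a)x)$, where $a$ runs over a finite generating set of $P$. Then $(\lambda_i)$ is bounded, and in case (a) the group $\varphi_i(P)$ fixes a point for all large $i$.

Suppose that $\lambda_i\to\infty$ along a subsequence. Base $X$ at a point displaced by at most $2\lambda_i$, rescale by $1/\lambda_i$, and take the ultralimit. This is a real tree on which $P$ acts with no global fixed point.

Let $g,h\in P$ fix an arc, and approximate it by segments $J_i\subset X$ of length comparable to $\lambda_i$. The elements $\varphi_i(g)$ and $\varphi_i(h)$ move the endpoints of $J_i$ by $o(\lambda_i)$. So they act on its middle half as translations by $o(\lambda_i)$. This is exact in case (a), and holds up to an error tending to zero in case (b).

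Put $c=[g,h]$. In case (a), $\varphi_i(c)$ fixes a long segment, so $c=1$. In case (b), the images of $c$, $gcg^{-1}$ and $hch^{-1}$ move the midpoint of $J_i$ by distances tending to zero. By the Margulis lemma and stable injectivity, these three elements commute. Maximal abelian subgroups of $P$ are malnormal, so again $c=1$. This contradicts Theorem 4.3, so $(\lambda_i)$ is bounded.

In case (a), suppose that $\varphi_i(P)$ has no fixed point along a subsequence. Take the ultralimit without rescaling, based at vertices of bounded displacement. It is a simplicial tree on which $P$ acts with abelian edge groups and no fixed point. This is again a contradiction, and the claim is proved.

Next we show that no stably injective sequence $\varphi_i:P\to G$ consists of pairwise non-conjugate maps. By the claim, $\varphi_i(P)$ fixes a point of $T$ for large $i$. This point is a vertex, since $P$ has elements whose squares do not commute. After conjugating and passing to a subsequence, all the images lie in one group $G_v$.

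Suppose that $v$ is Seifert. Then $G_v$ has a finite index subgroup $F\times\mathbb Z$ with $F$ free, and some finite index subgroup $P_0\leq P$ is sent into it by every $\varphi_i$. As $P_0$ has trivial centre, the projections $P_0\to F$ are stably injective. This contradicts the claim for $P_0$ and the Cayley tree of $F$.

So $v$ is hyperbolic. By the claim, there are points $x_i\in\mathbb H^3$ which the generators displace by at most a constant $\lambda$. Choose a $G_v$-invariant family of disjoint horoballs with cocompact complement. If $x_i$ were at depth greater than $\lambda$ in a horoball, then $\varphi_i(P)$ would preserve that horoball and be abelian. So after conjugation the $x_i$ stay in a compact set. By discreteness, there are only finitely many possibilities for $\varphi_i$, as required.

Consequently, for some finite $S\subset P\setminus\{1\}$, only finitely many conjugacy classes of homomorphisms kill no element of $S$. Add to $S$ a non-trivial element of the kernel of each of these which is not injective. ∎

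*Proof of Lemma 4.2.* If $x$ has an axis in $T$, then $C(x)$ acts faithfully on it by translations, and is cyclic. Otherwise $C(x)$ fixes the centre of the fixed set of $x$.

If this centre is the midpoint of an edge, or a hyperbolic vertex, then $C(x)$ has an abelian subgroup of index at most 2. The same holds if it is a Seifert vertex $v$ and $x\notin Z_v$, because non-trivial elements of $B_v$ have cyclic centralizers. In these cases squares in $C(x)$ commute.

If $x\in Z_v$, then $C(x)$ is the kernel of the action of $G_v$ on $Z_v$. This subgroup contains a non-abelian free group and fixes only $v$. The first two statements follow.

Fibre elements of adjacent vertices lie in a common edge group, so they commute. Conversely, if fibre elements $x\in Z_v$ and $y\in Z_{v'}$ commute, then $y$ fixes $v$. Thus $v$ lies in the star of $v'$. ∎

## 5. Preretractions

**Definition 5.1.** An endomorphism $\varphi$ of $G$ is a *preretraction* if there is a self-map $f$ of the vertex set of $T$, with $f(gv)=\varphi(g)f(v)$, such that:

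1. $\varphi$ restricts to a conjugation on the group of each hyperbolic vertex;
2. for each Seifert vertex $v$, the vertex $f(v)$ is Seifert and $1\neq\varphi(Z_v)\leq Z_{f(v)}$;
3. for each ordered pair $(v,v')$ of adjacent vertices, $(f(v),f(v'))$ lies in the $G$-orbit of $(v,v')$.

We show that a formula produces preretractions, and then that a preretraction cannot degenerate.

**Proposition 5.2.** *There is a condition, satisfied by the identity, such that each of its solutions in $G$ has a positive power which is a preretraction.*

**Proposition 5.3.** *Every preretraction is an automorphism.*

*Proof of Proposition 5.2.* For each $P$ in a set of representatives of the hyperbolic vertex groups, take the set $S$ given by Proposition 4.1. Take also representatives $j_1,\dots,j_s$ of the conjugacy classes of embeddings $P\to G$. We impose the following on $\varphi$.

(a) For each such $P$, the maps $\varphi j_1,\dots,\varphi j_s$ kill no element of $S$ and are pairwise non-conjugate.

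(b) For each Seifert vertex $v$, the element $\varphi(z_v)$ is a fibre element. Denote its vertex by $f_0(v)$.

(c) The map $f_0$ sends adjacent Seifert vertices to adjacent vertices. It is injective on the set of orbits of Seifert vertices, and on the set of orbits of ordered pairs of adjacent Seifert vertices.

The map $f_0$ is $\varphi$-equivariant, so (b) and (c) need only be checked on finitely many representatives. By Lemma 4.2, all this is expressed by one formula. The identity satisfies it.

Let $\varphi$ be a solution. By (a), composition with $\varphi$ permutes the conjugacy classes of embeddings of each $P$. By (c), $f_0$ permutes two finite sets of orbits. Choose $m\geq1$ such that the $m$-th powers of all these permutations are trivial.

Then $\varphi^m$ restricts on each hyperbolic vertex group $G_v$ to conjugation by some element $g_v$. For such a vertex, let $f(v)=g_vv$, the unique fixed point of $\varphi^m(G_v)$. For Seifert vertices, let $f=f_0^m$. The map $f$ is $\varphi^m$-equivariant, and it remains to check (3) for an edge $e=[v,v']$ with $v$ hyperbolic.

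The group $\varphi^m(G_e)=G_{g_ve}$ fixes $f(v')$, so $f(v')$ is an endpoint of $g_ve$. If $v'$ is Seifert, this forces $f(v')=g_vv'$. If $v'$ is hyperbolic, then $g_v^{-1}g_{v'}$ centralizes $G_e$ and so lies in $G_e$. Again $f(v')=g_vv'$. ∎

*Proof of Proposition 5.3.* By (3), $f$ is a simplicial map. The endomorphism $\varphi$ is injective on each edge group $G_e$. This is clear if $e$ has a hyperbolic endpoint. Otherwise, the two fibres in $G_e$ are sent to fibre elements of adjacent vertices, and these are independent.

We first show that $f$ is locally bijective. At a hyperbolic vertex where $\varphi$ is conjugation by $g$, we have $G_{ge}=\varphi(G_e)\leq G_{f(e)}$ for each incident edge $e$. So $f(e)=ge$.

Let $v$ be a Seifert vertex. After composing with a conjugation, we may assume that $f(v)=v$. Then $\varphi$ induces an endomorphism $\rho$ of $B_v$. It preserves the orientation character, because $\varphi(z_v)\neq1$. For an edge $e$ at $v$, the group $\varphi(G_e)$ has finite index in $G_{f(e)}$, and $f(e)$ is a $G_v$-translate of $e$ by (3). So Lemma 3.1(2) shows that $\rho$ is an automorphism. Maximal boundary subgroups are their own centralizers, hence
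$$\rho(G_e/Z_v)=G_{f(e)}/Z_v.\tag{5.1}$$
Thus $f$ is bijective on the edges at $v$. Being locally bijective, $f$ is an automorphism of $T$.

For a Seifert vertex $v$, put $k_v=[Z_{f(v)}:\varphi(Z_v)]$. Let $e=[v,v']$ be an edge. By (5.1), $[G_{f(e)}:\varphi(G_e)]=k_v$. If $v'$ is hyperbolic, this index is 1.

If $v'$ is Seifert, the same index also equals $k_{v'}$. Put $\Delta=[G_e:Z_vZ_{v'}]$, which depends only on the orbit of $e$. We compute the index of $\varphi(Z_vZ_{v'})$ in $G_{f(e)}$ in two ways, through $\varphi(G_e)$ and through $Z_{f(v)}Z_{f(v')}$. This gives
$$k_{v'}\Delta=\Delta\,k_vk_{v'}.$$
So $k_v=1$ in both cases, and $\varphi$ maps every vertex group $G_v$ isomorphically onto $G_{f(v)}$.

Fix a vertex $v$. If $\varphi(g)=1$, then $f(gv)=f(v)$. Hence $g\in G_v$, and so $g=1$. Now let $h\in G$. Since $f$ is onto and preserves each orbit of vertices, $hf(v)=f(gv)$ for some $g\in G$. Then $\varphi(g)^{-1}h\in G_{f(v)}=\varphi(G_v)$, so $\varphi$ is onto. ∎

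## 6. Homogeneity of 3-manifold groups

### 6.1. Seifert manifolds over hyperbolic orbifolds

Let $M$ be closed and Seifert fibred over a hyperbolic orbifold with group $B$. In the notation of Section 3.1, $G=\pi_1M$ is generated by the $a_i$, the $c_j$ and the fibre $z$, with relations
$$xzx^{-1}=z^{w(x)}\ \ (x=a_i,c_j),\qquad c_j^{\alpha_j}=z^{\beta_j},\qquad Wc_1\cdots c_r=z^b.$$
Here $\alpha_j$ and $\beta_j$ are coprime. The Euler number is $e=b-\sum\beta_j/\alpha_j$. The geometry is $\mathbb H^2\times\mathbb R$ if $e=0$, and $\widetilde{SL}_2$ otherwise. Two such groups with the same base are isomorphic if and only if their Euler numbers and their multisets $\{\beta_j/\alpha_j\}\subset\mathbb Q/\mathbb Z$ agree up to a common sign [Or].

Let $n$ be the least common multiple of the $\alpha_j$. Let $G^{(k)}$ be the group obtained by multiplying $b$ and all the $\beta_j$ by $k$.

Finite index subgroups of $B$ have trivial centralizer. So $\langle z\rangle$ is the set of elements commuting with all squares, and $\ker w$ is its centralizer. These definitions are first-order, and are the same for all groups of this kind.

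Let $G'$ be another such group. A homomorphism $\varphi:G\to G'$ is *fibred of degree $k$* if $\varphi(z)=z'^k$ and $w'\varphi=w$. It then induces a map $\bar\varphi:B\to B'$. We call $\varphi$ a *dilation* if moreover $\bar\varphi$ is an isomorphism. We make three observations.

- A dilation of degree $\pm1$ is an isomorphism. For $k$ prime to $n$, there is a dilation $G\to G^{(k)}$ of degree $k$ which fixes the generators $a_i$ and $c_j$.
- If $\varphi:G\to G'$ is a dilation of degree $k$, then $\varphi(a_i),\varphi(c_j),z'$ satisfy the relations of $G^{(k)}$. The resulting map $G^{(k)}\to G'$ is bijective on fibres and on bases, so it is an isomorphism. Since $G'$ is torsion-free, $k$ is prime to $n$.
- If $\varphi$ is a dilation of degree $k$ and $\delta:G\to\mathbb Z$ is a cocycle, then $x\mapsto z'^{\delta(x)}\varphi(x)$ is a dilation of degree $k+\delta(z)$.

### 6.2. Prime groups

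*Proof of Theorem 1.2.* If $M$ is neither Seifert fibred nor Sol, take the condition of Proposition 5.2. By Proposition 5.3, each solution has a power which is an automorphism, and so is an automorphism itself.

For Nil and Sol we use Lasserre's theorem [La]: a polycyclic-by-finite group is prime if the centre of each finite index subgroup $H$ has finite image in the abelianization of $H$. In the Sol case these centres are trivial. In the Nil case, a central element has a power in the centre of a Heisenberg lattice contained in $H$, and hence a power in $[H,H]$.

There remains the geometry $\widetilde{SL}_2$. Take the condition that $\varphi(z)$ is a non-trivial element of $\langle z\rangle$. A solution is fibred of some degree $k\neq0$.

Suppose that $\bar\varphi(B)$ has infinite index, so that it is a free product of cyclic groups. Its preimage in $G$ is an amalgam over $\langle z\rangle$ of infinite cyclic groups and of groups $\langle z\rangle\rtimes\mathbb Z$. This preimage therefore carries a $\mathbb Q$-valued cocycle which is non-zero on $z$. Pulling back gives a cocycle $\delta$ on $G$ with $\delta(z)\neq0$. But the relations of $G$ give $e\,\delta(z)=0$, which is impossible.

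So $\varphi$ is a dilation by Lemma 3.1(1), and $G\cong G^{(k)}$. Comparing Euler numbers gives $k=\pm1$. ∎

By Lemma 2.1, this proves Theorem 1.1 for all but two geometries.

### 6.3. The geometry $\mathbb H^2\times\mathbb R$

Assume that $e=0$. Then $G$ has an integral cocycle $\tau$ given by
$$\tau(z)=n,\qquad\tau(a_i)=0,\qquad\tau(c_j)=n\beta_j/\alpha_j.$$

**Lemma 6.1.** *Let $\varphi:G\to G'$ be a dilation of degree $k$, and let $\sigma\equiv k\pmod n$ be an automorphism of $\mathbb Z^\omega$. There is an isomorphism $G^\omega\to G'^\omega$ which sends $z$ to $z'^{\sigma(1)}$ and agrees with $\varphi$ on $\ker\tau$.*

*Proof.* The map $\mu=(\sigma-k)/n$ is an additive endomorphism of $\mathbb Z^\omega$. Extend $\varphi$ and $\tau$ to the ultrapowers. Then $\mu\tau$ is a cocycle, so $x\mapsto z'^{\mu\tau(x)}\varphi(x)$ is a homomorphism. It induces $\sigma$ on the fibres and an isomorphism on the bases. ∎

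**Lemma 6.2.** *If $M$ is not exceptional, there is a condition satisfied by the identity whose solutions in $G$ are all dilations.*

*Proof.* Require that $\varphi$ be fibred, that each $\bar\varphi(c_j)$ be non-trivial, and that no conjugate of $\bar\varphi(c_i)$ commute with $\bar\varphi(c_j)$ for $i\neq j$. Finite subgroups of $B$ are cyclic, so Lemma 3.1(3) or (4) applies. ∎

*Proof of Theorem 1.1(2).* There are three cases.

*Case 1: the underlying surface is neither $S^2$ nor $\mathbb RP^2$.* Let $\delta$ be the cocycle equal to 1 on $a_1$ and to 0 on the other generators. Put $g=a_1$ if the base is orientable, and $g=a_1a_2$ otherwise. Then $w(g)=1$, $\delta(g)=1$ and $\tau(g)=0$. Choose a prime $p\geq5$ not dividing $n$.

By Lemma 2.3 there is $\sigma$ congruent to 1 modulo $n$ and to 2 modulo $p$. Write $\sigma(1)=2+pm$ with $m\in\mathbb Z^\omega$. Lemma 6.1, applied to the identity, gives an automorphism of $G^\omega$ sending $g^pz$ to $g^pz^{2+pm}$. The automorphism $x\mapsto z^{-m\delta(x)}x$ sends the latter element to $g^pz^2$. So $g^pz$ and $g^pz^2$ have the same type.

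Suppose that an automorphism $\gamma$ of $G$ sends the first to the second. It preserves $\ker w$ and sends $z$ to $z^{\pm1}$. Applying $\tau$ gives $p\,\tau(\gamma(g))\pm n=2n$, so $p$ divides $3n$. This is a contradiction, and $G$ is not homogeneous.

*Case 2: $k\,I(M)=I(M)$ for some $k\not\equiv\pm1\pmod n$.* Then $k$ is prime to $n$ and $G^{(k)}\cong G$. So there is a dilation $\varphi:G\to G$ of degree $\pm k$. The subgroup $\ker\tau\cap\ker w$ embeds in $B$ with finite index. Let $\bar u$ be a finite tuple generating it. By Lemma 6.1, $\bar u$ and $\varphi(\bar u)$ have the same type.

Suppose that $\gamma(\bar u)=\varphi(\bar u)$ for an automorphism $\gamma$. Then $\bar\gamma^{-1}\bar\varphi$ fixes pointwise a normal subgroup of $B$ with trivial centralizer, so it is the identity. Hence $\varphi(x)=z^{\delta(x)}\gamma(x)$ for an integral cocycle $\delta$. The relations $\alpha_j\delta(c_j)=\beta_j\delta(z)$ show that $n$ divides $\delta(z)$. Comparing degrees gives $k\equiv\pm1\pmod n$. So again $G$ is not homogeneous.

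*Case 3: neither of the above holds.* Then $M$ is not exceptional. Let $\bar u$ and $\bar v$ have the same type, and put $U=\langle\bar u\rangle$. Lemmas 2.1 and 6.2 give dilations $\varphi,\psi$, of degrees $k,l$, with $\varphi(\bar u)=\bar v$ and $\psi(\bar v)=\bar u$.

The group $B$ is generated by the $c_j$ and at most one element $a_1$, which reverses orientation. So every integral cocycle on $B$ is a multiple of $\eta$, and vanishes on $\ker w$. The cocycle $\tau\psi\varphi-kl\tau$ kills $z$, and therefore vanishes on $\ker w$. If $\tau$ is non-zero on $U\cap\ker w$, it follows that $kl=1$, and $\varphi$ is an automorphism.

Otherwise $\tau=i\eta$ on $U$ for some integer $i$. Since $G^{(k)}\cong G$, we have $k\,I(M)=\pm I(M)$, and hence $k=\pm1+nj$ for some $j$. The map
$$x\mapsto z^{\,j(i\eta(x)-\tau(x))}\varphi(x)$$
is a dilation of degree $\pm1$ which agrees with $\varphi$ on $U$. Thus $G$ is homogeneous. ∎

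### 6.4. Flat manifolds

There are six closed orientable flat 3-manifolds. Their groups are $\mathbb Z^3$, the groups $\mathbb Z^2\rtimes_A\mathbb Z$ with $A\in SL_2(\mathbb Z)$ of order $s\in\{2,3,4,6\}$, and the Hantzsche–Wendt group.

*End of the proof of Theorem 1.1(1).* Let $G$ be one of these groups. Its translation lattice $L$ is definable, as the set of elements commuting with all twelfth powers.

Let $\bar u$ and $\bar v$ have the same type, and put $U=\langle\bar u\rangle$. By Lemma 2.1 there are endomorphisms $\varphi,\psi$ with $\varphi(\bar u)=\bar v$ and $\psi(\bar v)=\bar u$, which preserve $L$ and induce bijections of the finite group $G/6L$. We look for an automorphism agreeing with $\varphi$ on $U$. We are free to compose $\varphi$ with an automorphism, changing $\bar v$ and $\psi$ accordingly.

If $G=\mathbb Z^3$, then $\varphi$ and $\psi$ are inverse isomorphisms between the smallest direct summands containing $\bar u$ and $\bar v$. An isomorphism between summands extends to $G$.

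Suppose that $G=P\rtimes_A\langle t\rangle$ with $P=\mathbb Z^2$. The map $\varphi$ restricts on $P$ to a matrix $X$ of determinant prime to 6, and $\varphi(t)=pt^k$ with $p\in P$ and $k$ prime to $s$. If $U\not\leq P$, then $k=\pm1$ because $\psi\varphi$ fixes $U$. If $U\leq P$, we may replace $k$ by the sign to which it is congruent modulo $s$. Since $A$ is conjugate to $A^{-1}$ in $GL_2(\mathbb Z)$, we may assume that $k=1$. Then $X$ commutes with $A$.

Let $E$ be the projection of $U\cap L$ to the first factor of $L=P\times\langle t^s\rangle$. It is fixed pointwise by $\psi\varphi$. The group $U$ is generated by $U\cap P$ and one element $qt^j$ with $j\geq0$, and
$$\varphi(qt^j)=(Xq+Dp)\,t^j,\qquad D=1+A+\dots+A^{j-1}.$$
It suffices to find $X'\in GL(P)$ commuting with $A$ such that $X'=X$ on $E$ and $Xq-X'q\in DP$, since we can then adjust $p$. If $A^j=1$, then $q\in E$ and the last requirement is automatic.

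- If $s=2$, extend $X|_E$ to an automorphism of $P$ as in the abelian case. When $A^j\neq1$ we have $D=1$.
- If $s\geq3$ and $E\neq0$, then $\psi\varphi$ acts on $P$ as a similarity fixing a non-zero vector. So $X\in GL(P)$.
- If $s\geq3$ and $E=0$, identify $P$ with the ring $\mathbb Z[A]$ of Gaussian or Eisenstein integers. When $A^j\neq1$, the quotient by $D$ is $0$, $\mathbb F_2$, $\mathbb F_3$ or $\mathbb F_4$, and each of its units lifts to a unit of the ring. Take for $X'$ a unit congruent to $X$ modulo $D$.

Finally, let $G=\langle x,y\mid xy^2x^{-1}=y^{-2},\ yx^2y^{-1}=x^{-2}\rangle$. Then $G/L\cong(\mathbb Z/2)^2$ acts diagonally on $L=\mathbb Z^3$ by its three non-trivial characters $w_i$. The automorphisms $(x,y)\mapsto(y,x)$ and $(x,y)\mapsto(x,xy)$ induce generators of $\operatorname{Aut}(G/L)$. So we may assume that $\varphi$ is the identity on $G/L$. Replacing $\psi$ by $(\psi\varphi)^5\psi$, we may assume the same of $\psi$.

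Write $\varphi(g)=\delta(g)g$ with $\delta(g)\in L$. The $i$-th coordinate $\delta_i$ is a cocycle for $w_i$, and $\varphi$ acts diagonally on $L$, with entries $k_i$. If the $i$-th coordinate is non-zero on $U\cap L$, then $k_i=\pm1$. If not, $\delta_i$ vanishes on $U\cap L$, and hence on $U\cap\ker w_i$. It then agrees on $U$ with a multiple of $(1-w_i)/2$. Replacing $\delta_i$ by this multiple changes $k_i$ to 1 and leaves $\varphi|_U$ unchanged. After these replacements, $\varphi$ is an automorphism. ∎

## 7. Characterization of elementarily equivalent groups

*Proof of Theorem 1.3.* Put $G=\pi_1M$ and $G'=\pi_1N$. Recall that closed aspherical 3-manifolds with isomorphic groups are homeomorphic [AFW].

(1) Suppose that $G\equiv G'$ and that $M$ is not flat. By Theorem 1.2 and Lemma 2.2, $G$ embeds in $G'$ as a retract. The corresponding cover of $N$ has non-zero third homology, so it is a finite cover. The kernel of the retraction is therefore finite, hence trivial.

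If $M$ is flat, the same argument with the roles exchanged shows that $N$ has geometry $\mathbb E^3$ or $\mathbb H^2\times\mathbb R$. The law $[x^{12},y^{12}]=1$ excludes the latter. Elementarily equivalent finitely generated virtually abelian groups have the same finite quotients [Og2], and hence the same abelianization. The abelianization distinguishes the six flat manifolds.

(2) Lemma 6.1, applied to the dilation $G\to G^{(k)}$, shows that $G\equiv G^{(k)}$.

Conversely, suppose that $G\equiv G'$. By (1), $N$ has geometry $\mathbb H^2\times\mathbb R$. The condition $\theta$ of Lemma 6.2 has a solution $\varphi:G\to G'$, which is fibred. Let $\chi$ be a formula true of the generators of $B$. In $G$, the image modulo the fibre of every solution of $\theta$ satisfies $\chi$. This is a first-order statement, so it also holds in $G'$. Hence $\bar\varphi:B\to B'$ is an elementary embedding.

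By Lemma 2.2, its image is a retract. The image has finite index, because $B$ is not virtually free. As $B'$ has no non-trivial finite normal subgroup, $\bar\varphi$ is onto. So $\varphi$ is a dilation, and $G'\cong G^{(k)}$ for some $k$ prime to $n$.

(3) The groups of closed orientable hyperbolic surfaces are all elementarily equivalent [Se1, KM], and so are their products with $\mathbb Z$. Conversely, if $G\equiv G'$, then $N$ is exceptional by (1) and (2). Its base is orientable because $G'$ has non-trivial centre, so $N$ is a product. ∎

## 8. Virtually free groups

We give two examples proving Proposition 1.4. The residue 2 has order 12 modulo 13, and we have $2^5\equiv6$ and $6^5\equiv2$. Fix an automorphism $\sigma\equiv5\pmod{12}$ of $\mathbb Z^\omega$.

**Example 8.1.** Let $V=(\mathbb Z/13)^2\rtimes\mathbb Z$, where the generator acts on the two factors by 2 and by 6. Exchanging the factors and applying $\sigma$ to $\mathbb Z^\omega$ defines an automorphism of $V^\omega$. So the generators of the two factors have the same type. An automorphism of $V$ acts on the quotient $\mathbb Z$ by $\pm1$. Since $6\not\equiv2^{\pm1}\pmod{13}$, it cannot send one factor to the other. Thus $V$ is not homogeneous.

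For an example which is not virtually cyclic we use Sela's theorem that $A\equiv A'$ and $B\equiv B'$ imply $A*B\equiv A'*B'$ [Se3]. We know this theorem only in preprint form, and use it nowhere else in the paper. The factors below are of the kind introduced by Baumslag [Ba], and the argument is a free product analogue of the crystallographic examples in [AP].

**Example 8.2.** Let $V_s=\mathbb Z/13\rtimes\mathbb Z$, where the generator acts by $s$. As above, $V_2$ and $V_6$ are not isomorphic, but $\sigma$ gives an isomorphism between their ultrapowers. Hence the virtually free group $\Gamma=V_2*V_6$ is elementarily equivalent to $V_2*V_2$.

The automorphisms of $V_2*V_2$ permute its subgroups of order 13 transitively. So for every formula $\chi$, both groups satisfy the following sentence: if some element of order 13 satisfies $\chi$, then every element of order 13 has a non-trivial power satisfying $\chi$.

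Let $c\in V_2$ have order 13. Its type in $\Gamma$ is closed under conjunction, and $V_6$ has only twelve elements of order 13. One of them, say $c'$, therefore has the same type as $c$. The normalizers of $\langle c\rangle$ and $\langle c'\rangle$ in $\Gamma$ are $V_2$ and $V_6$, so no automorphism sends $c$ to $c'$. Thus $\Gamma$ is not homogeneous.
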